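\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\oP}{\overline{\mathcal P}}
\newcommand{\oS}{\overline{\mathcal S}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ext}{\mathrm{ext}}
\renewcommand{\d}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Wr}{Wr}
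\numberwithin{equation}{section}

\begin{document}

\title[Closed $r$-spin theory with negative twists]{Closed $r$-spin theory with arbitrary negative twists and the Gelfand--Dickey wave function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $r$-spin intersection numbers in every genus, with any number of marked points of arbitrary negative twist. We prove that they form a KP tau-function with an explicit initial condition, and that they give the general solution of the linear system for the wave function of the $r$-th Gelfand--Dickey hierarchy. Buryak, Clader and Tessler obtained the genus-zero part of one special solution from a single point of twist $-1$. The restriction of our result to twists $\ge-1$ proves their all-genus conjecture.
\end{abstract}

\maketitle

\section{Introduction}

By the Witten--Kontsevich theorem \cite{Wit91,Kon}, the integrals of $\psi$-classes over the moduli spaces $\M_{g,n}$ form a tau-function of the KdV hierarchy. Witten's generalization \cite{Wit93}, proved by Faber--Shadrin--Zvonkine \cite{FSZ}, concerns the spaces $\M^{1/r}_{g,\alpha}$ of curves with a line bundle $S$ such that
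\begin{equation}\label{eq:spin}
S^{\otimes r}\cong\omega_C\Big(-\sum_{i=1}^n\alpha_iz_i\Big).
\end{equation}
When the {\it twists} $\alpha_i$ lie in $\{0,\ldots,r-1\}$, these spaces carry Witten's class, and its $\psi$-integrals form a tau-function $\tau^c(T_1,T_2,\ldots)$ of the $r$-th Gelfand--Dickey hierarchy. Let $L$ be the corresponding Lax operator. The linear system for the wave function has a unique solution for each initial value, so its general solution is encoded in the series $\Psi(T,y)$ defined by
\begin{equation}\label{eq:Psi}
\frac{\d\Psi}{\d T_k}=(L^{k/r})_+\Psi,\quad k\ge1,\qquad\Psi|_{T_{\ge2}=0}=e^{yT_1}.
\end{equation}

Jarvis--Kimura--Vaintrob \cite{JKV} observed that in genus zero one of the twists may equal $-1$. Buryak--Clader--Tessler \cite{BCT} called the result {\it closed extended $r$-spin theory} and proved that its potential is the genus-zero part of $\log\Psi(T,0)$. They conjectured that all of $\log\Psi(T,0)$ arises from a geometric theory in higher genus with several points of twist $-1$. Buryak--Rossi \cite{BR} later constructed a different all-genus extension, with one such point, which for $r=2$ leads to the discrete KdV hierarchy. The series $\log\Psi(T,0)$ is also known to govern open $r$-spin theory in genus zero \cite{BCT2}, in genus one \cite{TZ}, and in all genera for $r=2$ \cite{BT}.

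In this paper we remove the restrictions on the genus, on the number of negative twists, and on their size. We compactify the space of $r$-spin curves with a section of $S$, and integrate over its virtual class the $\psi$-classes at the points of non-negative twist. Let $\cF(T,q)$ be the generating function, in which $q_m$ counts the points of twist $-m$. Our main result, Theorem~\ref{thm:main}, says that $e^{\cF}$ is a tau-function of the KP hierarchy whose Lax operator satisfies
\[
\cL^r|_{T_{\ge2}=0}=\d_x^r+rx+r\sum_{m\ge1}q_m\d_x^{-m}.
\]
It also expresses $e^{\cF}$ through Wronskians of $\Psi$. The simplest case is
\begin{equation}\label{eq:intro}
\log\Psi(T,y)=\sum_{k\ge1}T_ky^k+\cF(T,q)\big|_{q_m=y^{m-1}}-\cF(T,0).
\end{equation}
Thus the twists below $-1$ account for the dependence of the wave function on $y$. At $y=0$, equation~\eqref{eq:intro} is the conjecture of \cite{BCT}, and its genus-zero part with one twist $-1$ is the main theorem of that paper.

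Several ideas come from earlier work. Spin curves with a section underlie the construction of Witten's class by Chang--Li--Li \cite{CLL}. The closest predecessor of our moduli space is the logarithmic compactification of Chen--Janda--Ruan--Sauvaget \cite{CJRS}, whose reduced virtual class recovers Witten's class. We use instead a root stack at infinity, in the spirit of \cite{Cad}, and the ordinary virtual class. The key Lemma~\ref{lem:shift} is a family version of the shift operators of \cite{Sei,Iri}. It produces a cohomological field theory (CohFT) with superpotential $z^r+z^{-M}$ and volume form $dz$. For $M=1$ this CohFT was studied through Givental's formula in \cite{DNOPS,CLPS}, and the form $dz/z$ gives the Gromov--Witten theory of an orbifold line \cite{MT}. We pass to the hierarchy by Teleman's theorem and topological recursion, as was done for Witten's class in \cite{DNOPS,CCGG}, and we rely on the results of \cite{ABDKS1,ABDKS2,ABDKS3}. Deformations of $\tau^c$ by zero and negative times go back to \cite{KMMM}; for the series $\Psi(T,0)$, see also \cite{Ale,BY}.

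\subsection{Plan of the paper}
Section~\ref{sec:background} fixes notation. In Section~\ref{sec:geo} we define the correlators and express them through a semisimple CohFT. The main theorem is stated and proved in Section~\ref{sec:alg}. In Section~\ref{sec:conj} we deduce the conjecture of \cite{BCT} in its original normalization.

\section{Background on $r$-spin theory and the KP hierarchy}\label{sec:background}

Fix $r\ge2$. We work over $\C$, and cohomology has complex coefficients.

\subsection{Spin curves}
We compactify the space of solutions of \eqref{eq:spin} by twisted curves whose isotropy groups act faithfully on $S$ \cite{AJ}. The compactification used in \cite{BCT} maps to this one with degree one, so the two give the same integrals. All $\psi$-classes refer to coarse curves. Put
\[
D_{g,\alpha}:=-\chi(S)=\frac{(g-1)(r-2)+\sum_i\alpha_i}{r}.
\]
Suppose that $g=0$, that $-1\le\alpha_i\le r-1$, and that at most one twist is $-1$. Then $H^0(S)=0$, and the correlators of \cite{BCT} are
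\begin{equation}\label{eq:BCTdef}
r\int_{\M^{1/r}_{0,\alpha}}e\big((R^1\pi_*S)^\vee\big)\prod_i\psi_i^{d_i}.
\end{equation}

The {\it weight} of an insertion $\tau^\alpha_d$ is $k:=rd+\alpha+1$. The dimension condition $\sum d_i=3g-3+n-D_{g,\alpha}$ is equivalent to
\begin{equation}\label{eq:dim}
\sum_{i=1}^nk_i=(r+1)(2g-2+n).
\end{equation}
Each $k\ge1$ is the weight of a unique $\tau^\alpha_d$ with $0\le\alpha\le r-1$ and $d\ge0$. We set
\[
c_k:=r^{-d}\prod_{i=0}^d(\alpha+1+ri),
\]
so that $c_k=k$ for $k\le r$ and $c_{k+r}=\frac{k+r}{r}c_k$.

\subsection{The KP hierarchy}\label{sec:KP}
We identify $x=T_1$. The KP hierarchy is the system $\d\cL/\d T_k=[(\cL^k)_+,\cL]$ for an operator $\cL=\d_x+\sum_{i\ge1}u_i\d_x^{-i}$. We use the following facts \cite{Dic}. Every initial value $\cL|_{T_{\ge2}=0}$ extends to a unique formal solution. A solution has a tau-function $\tau$, unique up to the exponential of an affine linear function of $T$. The second derivatives of $\log\tau$ are universal differential polynomials in the $u_i$. In particular,
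\begin{equation}\label{eq:res}
\frac{\d^2\log\tau}{\d T_1\d T_k}=\res\cL^k,
\end{equation}
and these residues determine $\cL$.

We also need Darboux transformations \cite{CSY}. Let $f_1,\ldots,f_N$ solve $\d f/\d T_k=(\cL^k)_+f$ and have invertible Wronskian with respect to $x$. Let $G$ be the monic differential operator of order $N$ that annihilates them. Then $G\cL G^{-1}$ solves the KP hierarchy, with tau-function $\tau\cdot\Wr(f_1,\ldots,f_N)$.

Fix $\kappa$ with $\kappa^{2(r+1)}=-r$. By \cite{FSZ}, in the normalization of \cite[Section 4.2]{BCT} with $\varepsilon=1$, the substitution
\begin{equation}\label{eq:change}
t^\alpha_d=\kappa^{3k-(r+1)(2d+1)}r^dc_kT_k
\end{equation}
turns the closed $r$-spin partition function into a KP tau-function $\tau^c$ with $\tau^c(0)=1$. Its operator $L=\cL^r$ has initial value $\d_x^r+rx$. The string equation reads
\begin{equation}\label{eq:closedstring}
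O\log\tau^c=\frac12\sum_{a+b=r}abT_aT_b,\qquad O:=\frac{\d}{\d T_1}-\sum_{k\ge1}(k+r)T_{k+r}\frac{\d}{\d T_k},
\end{equation}
and $[O,L]=r$ \cite[proof of Lemma 4.5]{BCT}.

\section{Negative twists: geometry}\label{sec:geo}

Fix integers $K\ge1$ and $M\ge2K$. All twists will lie in $\{-K,\ldots,r-1\}$. The integer $M$ is auxiliary, and we will see that the correlators do not depend on it.

\subsection{Stable sections}
Let $(C;z_1,\ldots,z_n)\to B$ be a family of prestable curves of genus $g$ over a smooth proper Deligne--Mumford stack, and let $A$ be a line bundle on $C$. Let $X_A\to C$ be the root stack of $\PP(A\oplus\cO)$, of order $r$ along the zero section of $A$ and of order $M$ along infinity. A map to $X_A$ over $C$ consists of line bundles $J,P$ and
\begin{equation}\label{eq:data}
J^{\otimes r}\cong A\otimes P^{\otimes M},\qquad s\in H^0(J),\quad p\in H^0(P)\quad\text{without common zeros.}
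\end{equation}
The fibre of $X_A$ is an orbifold line $X$ with points $0=\{s=0\}$ and $\infty=\{p=0\}$ of orders $r$ and $M$. The relative tangent bundle is $(J\oplus P)/\cO$.

A {\it contraction} is a map $c\colon C'\to C$ of $n$-pointed genus-$g$ curves, with $C'$ twisted, which on each fibre passes to the coarse curve and contracts some trees of rational curves. A {\it stable section} is a contraction together with data \eqref{eq:data} on $C'$, subject to two conditions. The isotropy groups act faithfully on $J\oplus P$, and $\deg J>0$ on each contracted component with fewer than three special points. Its {\it degree} is $\delta:=M\deg P\in\Z$.

Equivalently, a stable section is a twisted stable map $f\colon C'\to X_A$ over $B$ whose projection to $C$ stabilizes to the identity of $(C;z_1,\ldots,z_n)$. By \cite[Theorem 1.4.1]{AV}, the stable sections of degree $\delta$ therefore form a proper Deligne--Mumford stack $\rho\colon\oS_\delta(A)\to B$.

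Let $\fM(C)$ be the stack of contractions. Near a given contraction, we can make $C$ stable by adding $l$ local sections over which $c$ is an isomorphism. This identifies $\fM(C)$ locally with an open substack of
\begin{equation}\label{eq:local}
\fM^{\mathrm{tw}}_{g,n+l}\times_{\M_{g,n+l}}B .
\end{equation}
Stabilization is flat \cite{Beh,Ols}, so $\fM(C)$ is flat over $B$ of relative dimension zero. Over $\fM(C)$, the stack $\oS_\delta(A)$ is open in the stack of sections of the smooth morphism $c^*X_A\to C'$. It thus has the relative perfect obstruction theory $(R\pi_*f^*T_{X_A/C})^\vee$ and a virtual class \cite{BF,Man} of dimension
\begin{equation}\label{eq:vdim}
\dim B+\chi(J)+\chi(P)-(1-g).
\end{equation}

\subsection{Definition of the correlators}
Let $2g-2+n>0$, let $C$ be the universal curve over $\M_{g,n}$, and put
\[
A_\alpha:=\omega_C\Big(\sum_{\alpha_i\ge0}z_i-\sum_{\alpha_i<0}\alpha_iz_i\Big).
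\]
Define $\oP_{g,\alpha}\subset\oS_0(A_\alpha)$ by the following conditions on the $i$-th marked point of $C'$:
\begin{enumerate}
\item if $\alpha_i<0$, it has trivial isotropy;
\item if $0\le\alpha_i\le r-2$, the bundle $J$ has age $(\alpha_i+1)/r$ there, so that $s$ vanishes there;
\item if $\alpha_i=r-1$, it has trivial isotropy and $s$ vanishes there.
\end{enumerate}
The conditions on isotropy are open and closed. We impose the vanishing in (c) on the virtual class by the localized Euler class of the fibre of $J$.

Let $S$ be the sheaf of sections of $J$ that vanish at the points of non-negative twist, viewed on the curve without orbifold structure at the markings. On the open substack where $p$ has no zeros, $P$ is trivial, no component is contracted, and $S$ satisfies \eqref{eq:spin}. This substack is the space of $r$-spin curves with a section $s\in H^0(S)$, with obstruction theory $(R\pi_*S)^\vee$. By \eqref{eq:vdim}, the proper stack $\oP_{g,\alpha}$ has virtual dimension $3g-3+n-D_{g,\alpha}$. We define
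\begin{equation}\label{eq:def}
\la\tau^{\alpha_1}_{d_1}\cdots\tau^{\alpha_n}_{d_n}\ra_g:=\int_{[\oP_{g,\alpha}]^{\vir}}\psi_1^{d_1}\cdots\psi_n^{d_n},
\end{equation}
where the $\psi$-classes are those of $C'$. Throughout, $d_i=0$ whenever $\alpha_i<0$, as in the potentials of \cite{BCT}. The correlator vanishes unless \eqref{eq:dim} holds.

\begin{prop}\label{prop:genus0}
Suppose that $g=0$, all twists are $\ge-1$, and at most one equals $-1$. Then $\oP_{0,\alpha}=\M^{1/r}_{0,\alpha}$, and its virtual class is $e(R^1\pi_*S)$. Hence \eqref{eq:BCTdef} equals $(-1)^{D_{0,\alpha}}r$ times \eqref{eq:def}.
\end{prop}

\begin{proof}
Here $A_\alpha=\omega_{\log}$. Consider the union of the irreducible components of $C'$ on which $p\equiv0$, and let $Z$ be one of its connected components. Since $s$ has no zeros on $Z$, the curve $Z$ contains no point of non-negative twist. So it contains at most one marked point, and it meets the rest of $C'$ in $\nu\ge1$ nodes.

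If $c(Z)$ is a curve, it has at most $\nu+1$ markings and attaching nodes in total. Therefore $\deg c^*\omega_{\log}|_Z\le\nu-1$, which also holds if $c(Z)$ is a point. As $J|_Z$ is trivial, we get $M\deg P|_Z\ge1-\nu$. On the components with $p\not\equiv0$, every zero of $p$ contributes at least $1$ to $M\deg P$, and the $\nu$ nodes are such zeros.

Thus $\delta$ is at least the number of curves $Z$. Since $\delta=0$, there are none, and then $p$ has no zeros at all. The claim now follows from $H^0(S)=0$.
\end{proof}

The generating function is
\begin{equation}\label{eq:F}
\cF(T,q):=\sum_{2g-2+n>0}\frac{r^{2g-2+n}}{n!}\sum_{\alpha_i,d_i}\la\tau^{\alpha_1}_{d_1}\cdots\tau^{\alpha_n}_{d_n}\ra_g\prod_{i=1}^n\mathsf t^{\alpha_i}_{d_i},
\end{equation}
where $\mathsf t^\alpha_d=c_kT_k$ for $\alpha\ge0$ and $\mathsf t^{-m}_0=q_m$ for $1\le m\le K$. By \eqref{eq:dim}, it lies in $\C[q][[T]]$ and vanishes at $T=0$.

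\subsection{Properties of the virtual class}
We return to a general family $(C,A)$. Let $I\to B$ be the relative inertia stack of the fibre of $X_A$ over a marked point or a node. Define classes $e_\alpha\in H^*(I)$ for $-M-1\le\alpha\le r-1$ as follows. On the untwisted sector, put
\[
e_{-1}:=1,\qquad e_{r-1}:=c_1(J),\qquad e_{-M-1}:=c_1(P).
\]
For $0<k<r$, let $e_{k-1}$ be the fundamental class of the sector where $J$ has age $k/r$. For $0<k<M$, let $e_{-k-1}$ be that of the sector where $P$ has age $k/M$. The Chen--Ruan degree $|e_\alpha|$ is $(\alpha+1)/r$ for $\alpha\ge-1$ and $-(\alpha+1)/M$ for $\alpha\le-1$.

The classes $e_{-M},\ldots,e_{r-1}$ form a basis of $H^*(I)$ over $H^*(B)$, and the fibrewise orbifold Poincar\'e pairing $(\cdot,\cdot)$ is perfect. We write
\[
\la\tau_{d_1}(\gamma_1),\ldots,\tau_{d_n}(\gamma_n)\ra^A_\delta:=\rho_*\Big(\prod_i\psi_i^{d_i}\mathrm{ev}_i^*\gamma_i\cap[\oS_\delta(A)]^{\vir}\Big)\in H^*(B),
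\]
and abbreviate $\tau_0(\gamma)$ to $\gamma$. The usual axioms of Gromov--Witten theory take the following form.

\begin{lemma}\label{lem:axioms}
\begin{enumerate}
\item These classes commute with pullback along maps $B'\to B$ of smooth proper stacks.
\item Suppose that $C$ is obtained by gluing two markings of a possibly disconnected family. Then the class of $C$ is that of the unglued family, with the inverse of the pairing inserted at the two markings. For a disconnected family we multiply the classes of the two parts and sum over the splittings of $\delta$.
\item Let $\pi\colon\M_{g,n+1}\to\M_{g,n}$ forget the last point, and let $A'=\omega_{\log}(-z_{n+1})$. Then
\begin{align*}
\la\gamma_1,\ldots,\gamma_n,1\ra_\delta^{A'}&=\pi^*\la\gamma_1,\ldots,\gamma_n\ra_\delta^{\omega_{\log}},\\
\pi_*\la\gamma_1,\ldots,\gamma_n,c_1(P)\ra_\delta^{A'}&=\frac\delta M\la\gamma_1,\ldots,\gamma_n\ra_\delta^{\omega_{\log}}.
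\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
We follow \cite{Beh} and \cite[Sections 5, 6 and 8]{AGV}.

(a) The stacks and the obstruction theory commute with base change. By flatness, $[\fM(C)]$ pulls back to the fundamental class. Virtual pullback commutes with Gysin maps \cite{Man}.

(b) Over the given node of $C$, the two branches are joined in $C'$ by a chain of nodes, with smoothing parameters $t_j$ and isotropy orders $r_j$. In the chart \eqref{eq:local}, the equation of the boundary divisor of $\M_{g,n+l}$ pulls back to $\prod t_j^{r_j}$. Hence $[\fM(C)]$ is the pushforward of the stack of contractions with a chosen node in this chain, weighted by the order of that node. Cutting there identifies stable sections with stable sections of the unglued family whose two evaluations match. The normalization sequence of $f^*T_{X_A/C}$ identifies the virtual class with the Gysin pullback along the relative diagonal, as in \cite[Proposition 5.3.1]{AGV}. The weights $r_j$ convert the diagonal of the rigidified inertia stack into the inverse of the pairing on $I$.

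(c) The bundle $A'$ is the pullback of $\omega_{\log}$ from the universal curve over $\M_{g,n}$. So the part of $\oS_\delta(A')$ with untwisted last marking is the universal twisted curve over $\oS_\delta(\omega_{\log})$, and its virtual class is the flat pullback \cite[Section 8.1]{AGV}. This curve maps with degree one onto $\oS_\delta(\omega_{\log})\times_{\M_{g,n}}\M_{g,n+1}$, which gives the first formula. The second holds because $P$ has degree $\delta/M$ on its fibres.
\end{proof}

The next lemma trades a twist of $A$ for a change of insertion.

\begin{lemma}\label{lem:shift}
Let $-M\le\alpha\le r-1$, and let the dots stand for arbitrary insertions $\tau_{d_i}(e_{\alpha_i})$ at $z_1,\ldots,z_{n-1}$. Then
\[
\la\ldots,e_\alpha\ra^{A(z_n)}_\delta=
\begin{cases}
\la\ldots,e_{\alpha-1}\ra^A_\delta,&\text{if }\alpha\ge0,\\
\la\ldots,e_{\alpha-1}\ra^A_{\delta+1},&\text{if }\alpha<0.
\end{cases}
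\]
\end{lemma}

\begin{proof}
Blow up $z_n\times\{0\}$ in $C\times\PP^1$. This gives a prestable family over $B\times\PP^1$, whose last marking is the strict transform $\tilde z$ of $z_n\times\PP^1$. Equip it with the pullback of $A$ twisted by $\tilde z$. Over $\infty\in\PP^1$ we obtain $(C,A(z_n))$. Over $0$ we obtain $C\cup E$, where $E\to B$ is a $\PP^1$-bundle containing $\tilde z$; the line bundle is $A$ on $C$ and has degree one on the fibres of $E$.

By Lemma~\ref{lem:axioms}(a) and (b), the left-hand side equals $\sum_\epsilon\la\ldots,\Sigma_\epsilon\ra^A_{\delta-\epsilon}$. Here $\Sigma_\epsilon\in H^*(I)$ is defined by requiring $(\Sigma_\epsilon,\gamma)$ to be the degree-$\epsilon$ class of $E$, with $e_\alpha$ at $\tilde z$ and $\gamma$ at the node.

Consider a stable section over $E$. The bundle $J$ has non-negative degree on every component, and total degree $(\epsilon+1)/r$. Hence $\epsilon\ge-1$. If $\epsilon=-1$, then $p\equiv0$ and no component is contracted. Put
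\[
(a,b):=\Big(\frac{\alpha-\epsilon}r,-\frac\epsilon M\Big)\ \text{ if }\alpha\ge0,\qquad(a,b):=\Big(-\frac{\epsilon+1}r,-\frac{\alpha+1+\epsilon}M\Big)\ \text{ if }\alpha<0.
\]
The class $\Sigma_\epsilon$ lives on the sector whose ages are the fractional parts of $a$ and $b$. This sector has relative dimension one if both numbers are integers, has relative dimension zero if exactly one is, and is empty otherwise. By \eqref{eq:vdim}, the virtual class capped with $e_\alpha$ has relative dimension $1+\lfloor-a\rfloor+\lfloor-b\rfloor$. So $\Sigma_\epsilon$ has codimension $\lfloor a\rfloor+\lfloor b\rfloor$ in its sector.

First, suppose that $\alpha<0$. For $\epsilon\ge0$ we have $a<0$ and $b<1$, so $\Sigma_\epsilon=0$. For $\epsilon=-1$, a stable section is just a choice of the $M$-th root $P$, and these choices form a $\mu_M$-gerbe over $B$. The pushforward of $P$ to the coarse curve has degree $-1$, so there are no obstructions. Thus $(\Sigma_{-1},\gamma)$ is $1/M$ times the restriction of $\gamma$ to $\infty$ in the sector dual to that of $e_{\alpha-1}$. This says that $\Sigma_{-1}=e_{\alpha-1}$, also when $\alpha=-M$.

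Next, suppose that $\alpha\ge0$. The class $e_\alpha$ is supported on $\{s=0\}$, so $\Sigma_{-1}=0$. For $\epsilon>0$ we have $a<1$ and $b<0$, so $\Sigma_\epsilon=0$. The class $\Sigma_0$ is a constant multiple of $e_{\alpha-1}$. To find the constant, take $B$ to be a point and pair with $e_{r-1-\alpha}$, which forces $s$ to vanish at the node as well. If $p$ vanished identically on the non-contracted component, that component would have degree $-1$, and there would be a tree of positive degree over each of the two markings. This contradicts $\epsilon=0$. Hence $p$ has no zeros, and $s$ is a section of a line bundle of degree $-1$ on the coarse curve $\PP^1$. The space is an unobstructed $B\mu_r$, so $(\Sigma_0,e_{r-1-\alpha})=1/r=(e_{\alpha-1},e_{r-1-\alpha})$.
\end{proof}

\subsection{A semisimple CohFT}
The residue trivializes $\omega_{\log}$ at the markings. So for $A=\omega_{\log}$ we may take insertions in the Chen--Ruan cohomology $V$ of $X$. It has the basis $e_{-M},\ldots,e_{r-1}$, and $re_{r-1}=Me_{-M-1}$. Put
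\[
\Omega_{g,n}(\gamma_1,\ldots,\gamma_n):=\sum_{\delta\in\Z}\la\gamma_1,\ldots,\gamma_n\ra^{\omega_{\log}}_\delta\in H^*(\M_{g,n}).
\]
The sum is finite, since by \eqref{eq:vdim} the term of degree $\delta$ has codimension
\begin{equation}\label{eq:codim}
(g-1)\frac{r-2}r+\sum_i\Big(|\gamma_i|-\frac1r\Big)-\Big(\frac1r+\frac1M\Big)\delta .
\end{equation}
Let $*$ be the product on $V$ defined by $\Omega_{0,3}$, and let $\star$ be the small quantum product of $X$ with Novikov variable equal to $1$. Set
\[
W_0(z):=z^r+z^{-M}.
\]
Our conventions for CohFTs are those of \cite{PPZ}.

\begin{prop}\label{prop:cohft}
The classes $\Omega_{g,n}$ form a CohFT with unit $e_0$. The map $e_\alpha\mapsto z^\alpha$ identifies $(V,*)$ with the semisimple algebra $\C[z^{\pm1}]/(W_0')$, and
\[
(\gamma,\gamma')=\sum_{W_0'(a)=0}\frac{\gamma(a)\gamma'(a)}{W_0''(a)}.
\]
The CohFT is homogeneous, with grading operator $\mu(e_\alpha)=(|e_\alpha|-\frac12)e_\alpha$. The operator $U$ of multiplication by the Euler field is multiplication by $W_0$, and it equals $c_1(X)\star$.
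\end{prop}

\begin{proof}
The gluing axioms follow from Lemma~\ref{lem:axioms}(a) and (b). The two residue trivializations at a node differ by a sign, but the resulting automorphism of $X$ acts trivially on $V$. Lemma~\ref{lem:shift} for $\alpha=0$ and $\alpha=-M$, followed by Lemma~\ref{lem:axioms}(c), gives
\begin{equation}\label{eq:forget}
\Omega_{g,n+1}(\ldots,e_0)=\pi^*\Omega_{g,n}(\ldots),\qquad
\pi_*\Omega_{g,n+1}(\ldots,e_{-M})=\sum_\delta\frac\delta M\la\ldots\ra_\delta^{\omega_{\log}}.
\end{equation}

Over $\M_{0,3}$ the bundle $\omega_{\log}(-z_3)$ is trivial, so its stable sections are the three-pointed stable maps to $X$. Lemma~\ref{lem:shift} therefore gives
\begin{equation}\label{eq:products}
e_\alpha*\gamma=e_{\alpha-1}\star\gamma,\qquad-M\le\alpha\le r-1.
\end{equation}
Since $e_{-1}$ is the unit of $\star$, we find that $e_0$ is the unit of $*$ and that $e_\alpha*e_{-1}=e_{\alpha-1}$. Thus $e_{-1}$ has an inverse $z$, and $e_\alpha=z^\alpha$. The relation $re_{r-1}=Me_{-M-1}$ becomes $W_0'(z)=0$. The two pairings in the statement are invariant, and both take the value $\frac1r\delta_{\alpha,r-2}$ on $(e_0,e_\alpha)$. Hence they agree.

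By \eqref{eq:codim} and \eqref{eq:forget}, $\Omega$ is homogeneous of conformal dimension $\frac{r-2}r$ for the Euler field
\[
\frac{r+M}re_{-M}+\sum_{\alpha=-M}^{r-1}\Big(1+\frac1r-|e_\alpha|\Big)t^\alpha e_\alpha ,
\]
which gives the formula for $\mu$. Finally, $\frac{r+M}rz^{-M}\equiv W_0$ modulo $W_0'$, and $c_1(X)=\frac{r+M}re_{-M-1}$. The claims about $U$ follow from \eqref{eq:products}.
\end{proof}

From now on we represent elements of $V$ by Laurent polynomials with exponents in $[-M-1,r-1]$. Such a representative is unique up to a constant multiple of $W_0'$. We will use twice the identity
\begin{equation}\label{eq:key}
W_0z^\beta=U_\beta+f_\beta W_0',\qquad f_\beta'=|e_\beta|z^\beta,
\end{equation}
in which $U_\beta$ is a representative of $Ue_\beta$. Explicitly, $(U_\beta,f_\beta)$ is $\big(\frac{r+M}rz^{\beta-M},\frac1rz^{\beta+1}\big)$ for $\beta\ge-1$ and $\big(\frac{r+M}Mz^{\beta+r},-\frac1Mz^{\beta+1}\big)$ for $\beta<-1$.

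\subsection{Descendants and the string equation}
Define operators $S_d$ on $V$ by $S_0=1$ and
\[
(S_d\gamma,\gamma'):=\sum_{\delta>0}\la\tau_{d-1}(\gamma),\gamma'\ra^X_{0,\delta},\qquad d\ge1,
\]
using the genus-zero Gromov--Witten invariants of $X$. Put $\Gamma^\alpha_d(u):=\sum_{j=0}^du^jS_{d-j}e_\alpha$. The symbol $[z^{-1}]$ denotes the coefficient of $z^{-1}$ in the expansion at $z=\infty$.

\begin{lemma}\label{lem:desc}
If \eqref{eq:dim} holds, then
\begin{equation}\label{eq:anc}
\la\tau^{\alpha_1}_{d_1}\cdots\tau^{\alpha_n}_{d_n}\ra_g=\int_{\M_{g,n}}\Omega_{g,n}\big(\Gamma^{\alpha_1}_{d_1}(\psi_1),\ldots,\Gamma^{\alpha_n}_{d_n}(\psi_n)\big).
\end{equation}
Moreover, for $0\le\alpha\le r-1$ and $k=rd+\alpha+1$,
\begin{equation}\label{eq:S}
(S_de_\alpha,e_\beta)=\frac k{rc_k}[z^{-1}]\,z^\beta W_0^{k/r-1}.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:anc} is an integral over $\oS_0(A_\alpha)$, with $e_{\alpha_i}$ inserted at the points of non-negative twist and $e_{-1}$ at the others. Apply Lemma~\ref{lem:shift} exactly $m-1$ times at each point of twist $-m$. This replaces $A_\alpha$ by $\omega_{\log}$ and the insertion at that point by $e_{-m}$. The virtual dimension increases strictly with the degree, so by \eqref{eq:dim} we may now sum over all degrees.

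The difference between $\psi_i$ on $C'$ and on $C$ is the pullback from $\fM_{g,n}$ of the divisor where the $i$-th marking lies on a rational tail with no other markings. Such a tail maps to the fibre $X$ over $z_i$. Cutting it off, as in \cite{KM}, replaces $\psi_i^d\gamma$ by $\bar\psi_i\psi_i^{d-1}\gamma+S_d\gamma$, where $\bar\psi_i$ is the class on $\M_{g,n}$. Iteration gives \eqref{eq:anc}.

For $\alpha\ge0$ we have $c_1(X)\cup e_\alpha=0$. The dimension constraint, the divisor equation and the topological recursion relation for $X$ (see \cite{Tse}) then give
\[
\Big(\frac kr-1+|e_\beta|\Big)(S_de_\alpha,e_\beta)=(S_{d-1}e_\alpha,Ue_\beta),\qquad d\ge1.
\]
The factor on the left is positive, so this recursion determines $S_de_\alpha$.

Denote the right-hand side of \eqref{eq:S} by $I_k(z^\beta)$, and extend $I_k$ linearly to Laurent polynomials. Then $I_k(W_0')=0$. For $k\le r$ we have $I_k(z^\beta)=\frac1r\delta_{\alpha+\beta,r-2}=(e_\alpha,e_\beta)$. For $k>r$ we have
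\[
I_{k-r}(W_0f)=\Big(\frac kr-1\Big)I_k(f),\qquad I_{k-r}(fW_0')=-I_k(f').
\]
Applying $I_{k-r}$ to \eqref{eq:key} shows that the $I_k$ satisfy the same recursion.
\end{proof}

\begin{lemma}\label{lem:string}
We have
\begin{equation}\label{eq:string}
O\cF=\frac12\sum_{a+b=r}abT_aT_b+\sum_{m\ge1}(r+m-1)q_mT_{r+m-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:anc} and the unit axiom, the usual string equation holds for $\la\tau^0_0\prod_{i=1}^n\tau^{\alpha_i}_{d_i}\ra_g$ whenever $2g-2+n>0$. Since $rc_{k+r}=(k+r)c_k$, these correlators cancel in $O\cF$. By \eqref{eq:dim}, the only remaining ones are $\la\tau^0_0\tau^\alpha_d\tau^\beta_0\ra_0$ with $\alpha\ge0$ and $k+\beta+1=r$. They equal $(S_de_\alpha,e_\beta)$, which is $k/(rc_k)$ by \eqref{eq:S}. Substituting into \eqref{eq:F} gives the right-hand side.
\end{proof}

\section{Negative twists: algebra}\label{sec:alg}

In this section we identify $\cF$. After stating the theorem, we recall the results on topological recursion that we need, prove two auxiliary lemmas, and then give the proof.

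\subsection{Main theorem}

\begin{thm}\label{thm:main}
The correlators \eqref{eq:def} do not depend on $M\ge2K$, so that $\cF$ is defined as a series in all the variables $q_1,q_2,\ldots$. It has the following properties.
\begin{enumerate}
\item The series $e^{\cF}$ is a tau-function of the KP hierarchy in the times $T$, and its Lax operator satisfies
\begin{equation}\label{eq:init}
\cL^r|_{T_{\ge2}=0}=\d_x^r+rx+r\sum_{m\ge1}q_m\d_x^{-m}.
\end{equation}
Together with \eqref{eq:string} and $\cF|_{T=0}=0$, this determines $\cF$.
\item Let $N\ge0$, let $y_1,\ldots,y_N\in\C$ be distinct, and put $q_m=\sum_iy_i^{m-1}$, so that $q_1=N$. Then
\begin{equation}\label{eq:wronskian}
e^{\cF(T,q)}=\tau^c(T)\,\frac{\Wr\big(\Psi(T,y_1),\ldots,\Psi(T,y_N)\big)}{\prod_{i<j}(y_j-y_i)}\prod_{i=1}^Ne^{-\sum_{k\ge1}T_ky_i^k}.
\end{equation}
In particular, $e^{\cF(T,0)}=\tau^c$, and \eqref{eq:intro} holds.
\end{enumerate}
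\end{thm}

\subsection{Brief review of topological recursion}
For small $v_0,\ldots,v_K\in\C$, the function
\[
W(z):=W_0(z)+\sum_{m=0}^Kv_mz^{-m}
\]
has $r+M$ simple critical points $a_i\in\C^*$. Let $\omega_{g,n}$ be the Eynard--Orantin differentials \cite{EO} of the spectral curve $\PP^1$ with the two functions $(W,z)$ and with $\omega_{0,2}=dz_1dz_2/(z_1-z_2)^2$. We fix the sign convention by
\[
\omega_{0,3}=\sum_i\Res_{z=a_i}\frac{\omega_{0,2}(z,z_1)\,\omega_{0,2}(z,z_2)\,\omega_{0,2}(z,z_3)}{dW(z)\,dz}.
\]
For $2g-2+n>0$, the form $\omega_{g,n}$ has no residues, and its poles lie at the $a_i$. Define functionals on differentials by
\[
\ell_k\omega:=-\Res_{z=\infty}W^{k/r}\omega\quad(k\ge1),\qquad
\ell_0\omega:=\int_\infty^0\omega,\qquad
\ell_{-k}\omega:=\frac1k\Res_{z=0}W^{k/M}\omega\quad(0<k<K).
\]
Let $\omega_g(k_1,\ldots,k_n)$ be the result of applying $\ell_{k_i}$ to the $i$-th argument of $\omega_{g,n}$ for all $i$. For $(g,n)=(0,2)$ we only allow $k_1,k_2\ge1$, and we first subtract $d\lambda_1d\lambda_2/(\lambda_1-\lambda_2)^2$, where $\lambda=W^{1/r}$. We use four known results.

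\smallskip
\noindent(TR1) {\it The Givental formula} \cite{DOSS}. Let $v=0$. For $\gamma\in V$ put $\xi_\gamma:=\sum_i\frac{\gamma(a_i)}{W''(a_i)(z-a_i)}$, and define $R(u)\in\mathrm{End}(V)[[u]]$ by the formal Gaussian integrals at $a_i$
\begin{equation}\label{eq:R}
(R^{-1}(u)\gamma)(a_i)=\sqrt{\frac{W''(a_i)}{2\pi u}}\int e^{-(W-W(a_i))/u}\xi_\gamma\,dW.
\end{equation}
Let $\Omega'$ be the CohFT obtained from the Frobenius algebra $V$ by the unit-preserving action of $R$. Then, with $e^\beta$ the basis dual to $e_\beta$,
\begin{equation}\label{eq:DOSS}
\omega_{g,n}=\sum_{\beta_i,j_i}\int_{\M_{g,n}}\Omega'_{g,n}(e^{\beta_1},\ldots,e^{\beta_n})\prod_{i=1}^n\psi_i^{j_i}\eta_{j_i,\beta_i}(z_i),\qquad
\eta_{j,\beta}:=-d\Big(-\frac d{dW}\Big)^j\xi_{e_\beta}.
\end{equation}
In general the translation in this formula is given by the Gaussian integrals of $dz$. It is the unit-preserving one here because $\xi_{e_0}dW=dz$.

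\smallskip
\noindent(TR2) {\it Variation} \cite[Theorem 5.1]{EO}. Suppose that a deformation of $W$ satisfies $\dot W\,dz=\ell\,\omega_{0,2}(z,\cdot)$ for a generalized cycle $\ell$, such as the functionals above. Then, for $(g,n)\ne(0,1)$, the derivative of $\omega_{g,n}$ at fixed values of $W$ is $\ell\,\omega_{g,n+1}$.

\smallskip
\noindent(TR3) {\it KP integrability} \cite{ABDKS2}, \cite[Theorem 1.1]{ABDKS3}. The exponential of
\[
\cG:=\sum_{\substack{g\ge0,\ n\ge1\\(g,n)\ne(0,1)}}\frac{\hbar^{2g-2+n}}{n!}\sum_{k_1,\ldots,k_n\ge1}\omega_g(k_1,\ldots,k_n)T_{k_1}\cdots T_{k_n}
\]
is a KP tau-function. Up to the sign of $\hbar$, this is the potential attached in those papers to the point $z=\infty$ and the local coordinate $1/\lambda$.

\smallskip
\noindent(TR4) {\it The $x$--$y$ swap formula for $n=1$} \cite[Section 7]{ABDKS1}; see also \cite[Section 2]{ABDKS2}. Define $Q_j(z)$ by
\[
\sum_{j\ge0}Q_ju^j=\exp\int_{-u/2}^{u/2}\big(W(z+\hbar t)-W(z)\big)dt.
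\]
Then
\[
\sum_{g\ge1}\hbar^{2g}\frac{\omega_{g,1}}{dW}=\sum_{j\ge1}\Big(-\frac d{dW}\Big)^{j-1}\frac{Q_j}{W'}.
\]

\subsection{Correlators and the spectral curve}
We have $W^{1/r}=z+O(z^{-1})$ at infinity. Since $M\ge2K$, we also have $W^{k/M}=z^{-k}+O(z)$ at zero for $0<k<K$. It follows that $\ell_{1-m}\,\omega_{0,2}(z,\cdot)=z^{-m}dz$ for $0\le m\le K$. The functionals are expressed through $W$ alone, so they commute with derivatives at fixed $W$. Hence (TR2) gives
\begin{equation}\label{eq:var}
\frac\d{\d v_m}\omega_g(k_1,\ldots,k_n)=\omega_g(k_1,\ldots,k_n,1-m),\qquad0\le m\le K.
\end{equation}

\begin{lemma}\label{lem:mirror}
If the weights $k_i$ satisfy \eqref{eq:dim}, then
\[
\omega_g(k_1,\ldots,k_n)\big|_{v=0}=\la\tau^{\alpha_1}_{d_1}\cdots\tau^{\alpha_n}_{d_n}\ra_g\prod_{k_i\ge1}c_{k_i}.
\]
\end{lemma}

\begin{proof}
We first show that $\Omega=\Omega'$. By Proposition~\ref{prop:cohft} and Teleman's theorem \cite[Theorem 1]{Tel} (see also \cite{PPZ}), $\Omega$ is obtained from $V$ by the unit-preserving action of the solution $R=1+O(u)$ of
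\begin{equation}\label{eq:Rode}
u\frac{dR}{du}+\mu R=\frac1u[R,U].
\end{equation}
This solution is unique even if $U$ has repeated eigenvalues. Indeed, $\mu=[R_1,U]$ has zero diagonal blocks with respect to the eigenspaces of $U$. So the equations $(j+\mu)R_j=[R_{j+1},U]$ determine first the off-diagonal and then the diagonal blocks of each $R_j$.

The function $z^\beta/W_0'$ is regular at $0$ and $\infty$, so it equals $\xi_{e_\beta}$ up to a constant. Constants affect neither \eqref{eq:R} nor \eqref{eq:DOSS}. Thus $e^{-W_0(a_i)/u}(R^{-1}(u)e_\beta)(a_i)$ is, up to a factor depending only on $i$, the integral
\[
H(e_\beta):=u^{-1/2}\int z^\beta e^{-W_0/u}dz.
\]
By \eqref{eq:key} and integration by parts, $u\d_uH(e_\beta)=H(\mu e_\beta)+u^{-1}H(Ue_\beta)$. This says that $u\d_uR^{-1}=R^{-1}\mu+u^{-1}[R^{-1},U]$, which is \eqref{eq:Rode}. Hence $\Omega=\Omega'$.

It remains to evaluate the functionals on $\eta_{j,\beta}$. For $k=rd+\alpha+1\ge1$, integration by parts gives
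\[
\ell_k\eta_{j,\beta}=\frac kr\Big(\frac kr-1\Big)\cdots\Big(\frac kr-j\Big)[z^{-1}]\,z^\beta W_0^{k/r-j-1}.
\]
For $j\le d$ this is $c_k(S_{d-j}e_\alpha,e_\beta)$, by \eqref{eq:S}. For $j>d$ it vanishes: if $\alpha=r-1$ the prefactor is zero, and otherwise the series is $O(z^{-2})$. So $\ell_k$ inserts $c_k\Gamma^\alpha_d(\psi)$ in \eqref{eq:DOSS}.

Now let $1\le m\le K$. For $j\ge1$, the function $(d/dW_0)^j\xi_{e_\beta}$ vanishes at $\infty$ and is $O(z^{M+1})$ at $0$. Hence $\ell_{1-m}\eta_{j,\beta}=0$. For $j=0$, the residue theorem gives
\[
\ell_{1-m}\eta_{0,\beta}=-\Big(\Res_{z=0}+\Res_{z=\infty}\Big)z^{-m}\xi_{e_\beta}dz=(e_{-m},e_\beta).
\]
So $\ell_{1-m}$ inserts $e_{-m}$, and the lemma follows from \eqref{eq:anc}.
\end{proof}

\begin{lemma}\label{lem:lax}
The Lax operator of the tau-function $e^{\cG}$ satisfies $\cL^r|_{T_{\ge2}=0}=W(\d_x)+\hbar x$.
\end{lemma}

\begin{proof}
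Fix $k\ge1$ and put $f(w)=w^{k/r}$. By (TR4) and integration by parts,
\[
\sum_{g\ge1}\hbar^{2g}\omega_g(k)=[z^{-1}]\sum_{j\ge1}Q_jf^{(j-1)}(W).
\]
The $Q_j$ do not depend on $v_0$. Differentiate in $v_0$ using \eqref{eq:var}, and add the genus-zero term $\omega_0(k,1)=\ell_k(dz-d\lambda)=[z^{-1}]f(W)$. This gives $\sum_{g\ge0}\hbar^{2g}\omega_g(k,1)=[z^{-1}]\sum_{j\ge0}Q_jf^{(j)}(W)$. By \eqref{eq:var} again, setting $T_1=x$ amounts to shifting $v_0$ by $\hbar x$. Therefore
\begin{equation}\label{eq:twopoint}
\frac{\d^2\cG}{\d T_1\d T_k}\Big|_{T_{\ge2}=0}=[z^{-1}]\sum_{j\ge0}Q_jf^{(j)}(W+\hbar x).
\end{equation}

Let $\Lambda:=W(\d_x)+\hbar x$. Call the {\it Weyl symbol} of an operator the result of applying $e^{-\frac12\d_x\d_z}$ to its ordinary symbol. Both symbols have the same coefficient of $z^{-1}$. Differentiation in $u$ shows that
\[
e^{u\Lambda}=e^{u\hbar x}\exp\int_0^uW(\d_x+\hbar t)\,dt,
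\]
so the Weyl symbol of $e^{u\Lambda}$ is $e^{u(W+\hbar x)}\sum_jQ_ju^j$. Hence, when $r$ divides $k$, the Weyl symbol of $\Lambda^{k/r}$ is $\sum_jQ_jf^{(j)}(W+\hbar x)$.

This sum converges in powers of $z^{-1}$, because $Q_j=O(z^{j(r-2)/3})$. Both it and the Weyl symbol of $\Lambda^{k/r}$ are $z^k$ times a series in $z^{-1}$ whose coefficients are polynomial in $k$. So they agree for all $k$. Thus \eqref{eq:twopoint} equals $\res\Lambda^{k/r}$, and the lemma follows from \eqref{eq:res}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the solution of the KP hierarchy with
\[
\cL^r|_{T_{\ge2}=0}=\d_x^r+\hbar x+\sum_{m\ge1}v_m\d_x^{-m},
\]
where $\hbar$ and all the $v_m$ are independent variables. Let $\mathcal H$ be the part of the logarithm of its tau-function of order at least two in $T$. By Section~\ref{sec:KP}, the coefficient of $T_{k_1}\cdots T_{k_n}$ in $\mathcal H$ is a polynomial in $\hbar$ and the $v_m$. By the scaling symmetry of the hierarchy, it is homogeneous of degree $\sum k_i$, where $\deg\hbar=r+1$ and $\deg v_m=r+m$.

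Take $v_0=0$. By (TR3) and Lemma~\ref{lem:lax}, the part of $\cG$ of order at least two in $T$ is obtained from $\mathcal H$ by setting $v_M=1$ and $v_m=0$ for all other $m>K$.

Consider a correlator with $n\ge2$ insertions of positive weights $k_i$ and with $l$ insertions of twists $-m_j$, where $1\le m_j\le K$. Condition \eqref{eq:dim} reads
\[
\sum_{i=1}^nk_i=(r+1)(2g-2+n)+\sum_{j=1}^l(r+m_j).
\]
By homogeneity, it says exactly that the monomial $\hbar^{2g-2+n}\prod v_{m_j}\prod T_{k_i}$ of $\cG$ comes from a monomial of $\mathcal H$ that does not contain $v_M$. It fails in the unstable case $(g,n,l)=(0,2,0)$. When it holds, \eqref{eq:var} and Lemma~\ref{lem:mirror} give
\[
\frac{\d^l\omega_g(k_1,\ldots,k_n)}{\d v_{m_1}\cdots\d v_{m_l}}\Big|_{v=0}=\Big\la\prod_{i=1}^n\tau^{\alpha_i}_{d_i}\prod_{j=1}^l\tau_0^{-m_j}\Big\ra_g\prod_{i=1}^nc_{k_i}.
\]
Comparing with \eqref{eq:F}, we conclude that, up to terms linear in $T$, the series $\cF$ equals $\mathcal H$ evaluated at
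\[
\hbar=r,\qquad v_m=rq_m\quad(m\le K),\qquad v_m=0\quad(m>K).
\]
No non-zero linear function of $T$ is annihilated by $O$, so \eqref{eq:string} determines the linear terms. This proves the independence of $M$ and part (a).

For part (b), we check that the right-hand side of \eqref{eq:wronskian} has the properties listed in (a). It equals $1$ at $T=0$. By Section~\ref{sec:KP}, it is a tau-function of $GL^{1/r}G^{-1}$, where $G|_{T_{\ge2}=0}=\prod_i(\d_x-y_i)$. At $T_{\ge2}=0$ we have
\[
G(\d_x^r+rx)G^{-1}=\d_x^r+rx+r\sum_i(\d_x-y_i)^{-1},
\]
which is \eqref{eq:init}.

It remains to verify the string equation. Put $\nabla_k:=\d/\d T_k-(L^{k/r})_+$. From $[O,L]=r$ we get $[O,L^{k/r}]=kL^{k/r-1}$. Hence $[O-rT_r,\nabla_k]$ equals $k\nabla_{k-r}$ for $k>r$ and vanishes for $k\le r$. So $(O-rT_r)\Psi$ solves the differential equations in \eqref{eq:Psi}. Its initial value is $ye^{xy}$, and therefore
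\[
O\Psi=(rT_r+y)\Psi.
\]
The derivation $O$ commutes with $\d_x$, so it multiplies the Wronskian by $\sum_i(rT_r+y_i)$. Moreover,
\[
O\Big(-\sum_kT_ky^k\Big)=-y+\sum_k(k+r)T_{k+r}y^k.
\]
Adding these contributions to \eqref{eq:closedstring} gives the right-hand side of \eqref{eq:string}.
\end{proof}

\begin{rmk}
For non-negative twists, the theorem shows that the $\psi$-integrals over $\oP_{g,\alpha}$ agree, up to normalization, with those of Witten's class. The classes themselves differ. For $g=n=1$ and $\alpha_1=0$, the virtual class has degree $\dim V=r+M$ over $\M_{1,1}$, whereas Witten's class has degree $r-1$. It is essential in \eqref{eq:def} to use the $\psi$-classes of $C'$.
\end{rmk}

\section{The Buryak--Clader--Tessler conjecture}\label{sec:conj}

We now restrict to twists $\ge-1$ and adopt the notation of \cite{BCT}. The genus of the curve is $h$, the number of points of twist $-1$ is $b\ge1$, and $g:=2h+b-1$. For $0\le\alpha_i\le r-1$, put
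\begin{equation}\label{eq:ext}
\Big\la\prod_{i=1}^n\tau^{\alpha_i}_{d_i}\,(\tau_0^{-1})^b\Big\ra_h^{\frac1r,\ext}:=(-1)^{D+1-h}(-r)^{1-g}\int_{[\oP_{h,\alpha}]^{\vir}}\prod_{i=1}^n\psi_i^{d_i},
\end{equation}
where $\alpha=(\alpha_1,\ldots,\alpha_n,-1,\ldots,-1)$ and $D=D_{h,\alpha}$. Unstable correlators are zero. By Proposition~\ref{prop:genus0}, for $h=0$ and $b=1$ this is the definition \eqref{eq:BCTdef}. Set
\[
F_g^{\frac1r,\ext}:=\sum_{\substack{h\ge0,\ b\ge1\\2h+b-1=g}}\sum_{n\ge0}\frac1{b!\,n!}\sum_{\alpha_i,d_i}\Big\la\prod_{i=1}^n\tau^{\alpha_i}_{d_i}\,(\tau_0^{-1})^b\Big\ra_h^{\frac1r,\ext}\prod_{i=1}^nt^{\alpha_i}_{d_i}.
\]

The special solution $\Phi=\exp\sum_g\varepsilon^{g-1}\phi_g$ of \cite{BCT} becomes $\Psi(T,0)$ at $\varepsilon=1$. By \cite[Lemma 4.4]{BCT}, $\phi_g$ consists of those monomials $T_{k_1}\cdots T_{k_n}$ of $\log\Psi(T,0)$ for which $\sum k_i=(r+1)(g-1+n)$. In \cite{BCT} it is regarded as a function of the $t^\alpha_d$ through \eqref{eq:change} for $\alpha\le r-2$, and through $t^{r-1}_{j-1}=\kappa^{j(r-2)}j!\,r^jT_{jr}$. We write $\sqrt{-r}=\kappa^{r+1}$. The following statement is \cite[Conjecture 4.11]{BCT}.

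\begin{thm}
For every $g\ge0$,
\[
F_g^{\frac1r,\ext}=(-r)^{\frac{1-g}2}\phi_g\Big(t_*^{\le r-2},\frac1{\sqrt{-r}}t_*^{r-1}\Big).
\]
\end{thm}

\begin{proof}
After the rescaling of $t^{r-1}_*$ in the statement, the change of variables is \eqref{eq:change} for all $0\le\alpha\le r-1$. Put $\chi=2h-2+n+b$ and $|d|=\sum d_i$. By \eqref{eq:intro} at $y=0$ and by \eqref{eq:dim},
\[
\phi_g=\sum_{\substack{h\ge0,\ b\ge1\\2h+b-1=g}}\sum_{n\ge0}\sum_{\alpha_i,d_i}\frac{r^{\chi-|d|}}{b!\,n!}\Big\la\prod_i\tau^{\alpha_i}_{d_i}\,(\tau_0^{-1})^b\Big\ra_h\prod_ir^{d_i}c_{k_i}T_{k_i}.
\]
In each non-zero term, $\sum k_i=(r+1)\chi$ and $\chi-|d|=D+1-h$. By \eqref{eq:change}, the ratio of $\prod t^{\alpha_i}_{d_i}$ to $\prod r^{d_i}c_{k_i}T_{k_i}$ is
\[
\sqrt{-r}^{\,3\chi-2|d|-n}=(-r)^{\chi-|d|}\sqrt{-r}^{\,g-1}.
\]
So in $(-r)^{\frac{1-g}2}\phi_g$, written in the variables $t^\alpha_d$, each correlator \eqref{eq:def} appears with the factor $(-1)^{D+1-h}(-r)^{1-g}/(b!\,n!)$. This agrees with \eqref{eq:ext}.
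\end{proof}

\begin{rmk}
The moduli space has to be enlarged for the conjecture to hold. By \eqref{eq:anc} and \eqref{eq:S},
\[
\la\tau^0_1\tau^{-1}_0\tau^{-1}_0\ra_0^{\frac1r,\ext}=(S_1e_0,e_{-2})=1.
\]
The conjecture forces this value, since only $(h,b)=(0,2)$ contributes to $g=1$. But $\M^{1/r}_{0,(0,-1,-1)}$ has dimension zero, so no class on it can have a non-zero integral against $\psi_1$.
\end{rmk}

\end{document}
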